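\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\spt}{spt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}

\title[Invariant media on hyperbolic space]{Purely absolutely continuous spectrum for weak invariant media on hyperbolic space and on Bethe strips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider random perturbations of the Laplacian on real hyperbolic space, in the potential and in the leading coefficients. We prove that the spectrum stays purely absolutely continuous on any compact interval inside the free spectrum, provided that the perturbation is uniformly small and its law is invariant under isometries, or under a lattice. No independence, mixing or smoothness is assumed, so periodic media are included. The same holds on Bethe strips away from finitely many explicit energies, also where some channels are closed.
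\end{abstract}

\maketitle

\section{Introduction}

Klein's theorem \cite{Kl} says that, on a regular tree of degree at least three, a weak i.i.d.\ potential leaves the spectrum purely absolutely continuous on compact intervals inside the free band. Smallness alone does not suffice: arbitrarily weak radial random potentials destroy the absolutely continuous spectrum \cite[Proposition 1.1]{ASW}. The proofs of Klein's theorem use the independence of different branches and a recursion that comes from the absence of cycles. One may ask whether negative curvature and statistical homogeneity are enough by themselves.

To be precise, let $\HH$ be the hyperbolic space of dimension $n+1\ge2$ and curvature $-1$, and let $G$ be its group of orientation preserving isometries. The spectrum of $-\Delta$ is $[n^2/4,\infty)$. We consider
\[
Hu=-\rho^{-1}\operatorname{div}(A\nabla u)+Vu\qquad\text{on }L^2(\HH,\rho\,d\mathrm{vol}),
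\]
the self-adjoint operator with form domain $H^1(\HH)$. Here $\rho,V$ are real measurable functions and $A$ is a measurable field of real symmetric endomorphisms of the tangent bundle.

\begin{definition}
The triple $(A,\rho,V)$ is a \emph{medium of strength} $\lambda\le\frac12$ if $|A-\mathrm{Id}|$, $|\rho-1|$ and $|V|$ are at most $\lambda$ everywhere. A jointly measurable random medium is \emph{invariant} if its law is preserved by $G$, or by a lattice in $G$.
\end{definition}

\begin{question}
Does the spectrum remain absolutely continuous in every sufficiently weak invariant medium?
\end{question}

Our main result gives a positive answer on every compact interval inside the free spectrum.

\begin{theorem}\label{thm:main}
Let $I\subset(n^2/4,\infty)$ be a compact interval and let $p=4n+1$. There are $\lambda_0,C>0$, depending only on $n$ and $I$, such that the following holds for every invariant medium of strength $\lambda\le\lambda_0$.
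\begin{itemize}
\item[(i)] Almost surely the spectrum of $H$ in $I$ is purely absolutely continuous, and every point of $I$ is within $C\lambda$ of the spectrum.
\item[(ii)] If the law is preserved by $G$, then for every unit ball $B$, $E\in I$ and $\e\in(0,1]$,
\[
\EE\,\big\|\one_B\,\one_{[E-\e,E+\e]}(H)\,\one_B\big\|^p\le C\e^p .
\]
\end{itemize}
\end{theorem}

The theorem covers bounded alloy-type potentials, including Bernoulli ones, as well as potentials with arbitrarily long-range correlations. The constant $\lambda_0$ comes from compactness arguments, and we do not prove that the spectrum has no gaps in $I$.

\medskip
There is also a discrete version. Let $\TT$ be the regular tree of degree $K+1\ge3$, with adjacency operator $\mathcal A$, and let $S$ be a Hermitian $m\times m$ matrix with eigenvalues $s_1,\dots,s_m$. The operator on the \emph{Bethe strip} is
\[
H=\mathcal A\otimes1+1\otimes S+W\qquad\text{on }\ell^2(\TT;\C^m),
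\]
where $W$ is multiplication by random Hermitian matrices $W(z)$, $z\in\TT$.

\begin{theorem}\label{thm:strip}
Let $I$ be a compact interval that contains none of the numbers $s_j\pm2\sqrt K$ and $(s_j+s_l)/2$, $1\le j,l\le m$. There is $\lambda_0=\lambda_0(K,S,I)>0$ with the following property. If $\|W\|\le\lambda_0$ and the law of $W$ is invariant under $\operatorname{Aut}(\TT)$, then almost surely the spectrum of $H$ in $I$ is purely absolutely continuous.
\end{theorem}

For independent disorder on trees, further proofs and extensions of Klein's theorem are in \cite{FHS,KLW,AB,JL}. Aizenman, Sims and Warzel \cite{ASW} allow a weak correlation between branches and obtain an absolutely continuous component, without purity. On strips, purity was proved for independent disorder in \cite{FHH,KS,Sa}; the theorem of Klein and Sadel \cite{KS} concerns energies at which all channels are open, that is $|E-s_j|<2\sqrt K$ for all $j$. Resonant delocalization on strips is treated in \cite{Sh}. Beyond tree-like graphs, absolutely continuous spectrum has recently been obtained on the hyperbolic square lattice \cite{BO} and on $\mathbb Z^d$, $d\ge3$ \cite{OA}, again for independent potentials. We know of no earlier purity result, in any of these geometries, that assumes only invariance and smallness.

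\medskip
Theorem~\ref{thm:main} also applies to deterministic media that are periodic under a lattice. For example, let $g_0$ be a hyperbolic metric on a closed manifold of dimension $n+1$, and let $g$ be a metric with $(1-\lambda)g_0\le g\le(1+\lambda)g_0$. If $\lambda$ is small in terms of $n$ and $I$ only, then the Laplacian of $g$ on the universal cover is purely absolutely continuous in $I$. Without a group action, negatively curved manifolds can have embedded eigenvalues \cite{Do}. Absolute continuity is known for special classes of Hadamard manifolds, see \cite{BP}.

\medskip
The proof goes as follows. We introduce a random variable $\gamma$ that measures how strongly a quasimode can concentrate on a unit ball, and we bound its $p$-th moment in terms of itself. Such a bootstrap is used on trees in \cite{FHS}, where it rests on the recursion for the Green function. Here it comes from two blow-ups. Where $\gamma$ is large, a normalized quasimode is close to a free wave with integrable boundary values. Near a typical boundary point this wave is almost constant on horospheres, so it singles out a direction. As in subordinacy theory \cite{GP}, the Wronskian of two concentrated quasimodes must be small, and this prevents two different directions from occurring at one point. A point of concentration therefore marks a fixed proportion of a large ball, while a marked point is reached only from a narrow cone. Mass transport \cite{BS} turns this imbalance into a good-$\lambda$ inequality in the sense of Burkholder and Gundy \cite{BG}.

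\section{Notations and preliminary results}\label{s:notation}

Until Section~\ref{s:strip} we work on $\HH$. Balls are denoted by $B(o,r)$, and integrals without a specified measure are taken with respect to volume. Constants may depend on $n$ and $I$. They never depend on the medium, on the energy $E\in I$ or on the parameter $\e\in(0,1]$. We write $E=n^2/4+k^2$ with $k>0$.

\subsection{Coordinates and weights}
Given $o\in\HH$ and $\xi\in\partial\HH$, half-space coordinates $(x,y)\in\R^n\times(0,\infty)$ are \emph{adapted} to $(o,\xi)$ if $o=(0,1)$ and $\xi=\infty$. They are unique up to an orthogonal change of $x$. With $t=-\log y$ and $z=(x,y)$,
\begin{equation}\label{eq:geom}
d\mathrm{vol}=y^{-n}dx\,dt,\qquad e^{d(o,z)}\asymp\frac{(1+|x|+y)^2}{y},\qquad d(o,z)\ge|t|.
\end{equation}
We use the weights
\[
a_{o,\xi}(z)=(1+|x|+y)^{-n-1},\qquad w_{o,\xi}(z)=a_{o,\xi}(z)\,e^{-d(o,z)/2},
\]
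and the norm $\|u\|_{o,\xi}^2=\int w_{o,\xi}|u|^2$. For a second point $o'=(x',y')$ we have
\[
a_{o',\xi}(z)=\Big(\frac{y'}{y'+y+|x-x'|}\Big)^{n+1}.
\]
The logarithms of both weights are uniformly Lipschitz in $o$ and in $z$. Since $1+|x|+y\le(1+|x'|+y')+(y'+y+|x-x'|)$,
\begin{equation}\label{eq:weights}
a_{o,\xi}(o')\,a_{o',\xi}(z)\le C a_{o,\xi}(z)\big(a_{o',\xi}(z)+a_{o',\xi}(o)\big).
\end{equation}

\subsection{Quasimodes}
For $u$ in the domain $D(H)$ of $H$, put
\[
e_u=\e|u|^2+\e^{-1}|(H-E)u|^2,\qquad \Phi_{o,\xi}(u)=\int a_{o,\xi}\,e_u .
\]
If $\chi$ is Lipschitz with $|\chi|\le1$, Green's formula and the Cauchy--Schwarz inequality give, for $u,u'\in D(H)$,
\begin{equation}\label{eq:green}
\Big|\int A\nabla\chi\cdot(\overline{u'}\,\nabla u-u\nabla\overline{u'})\Big|\le2\int_{\spt\chi}\sqrt{e_ue_{u'}} .
\end{equation}
We define the \emph{concentration} at $o$ and two maximal functions of it:
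\begin{gather*}
\gamma(o)=\sup_{\xi\in\partial\HH}\ \sup_{0\ne u\in D(H)}\frac{\|u\|^2_{L^2(B(o,1))}}{\Phi_{o,\xi}(u)},\qquad
M(o)=\sup_{o'}e^{-d(o,o')/4}\gamma(o'),\\
N(o)^2=\sup_{T\ge1}\frac1T\int_{B(o,T)}e^{-nd(o,o')}M(o')^2\,do' .
\end{gather*}
One may restrict $\xi$ to a countable dense set, and $u$ to the image under $(H+i)^{-1}$ of a countable dense set. This gives the measurability of these quantities and of the events used below.

\begin{lemma}\label{l:basic}
The following hold.
\begin{itemize}
\item[(i)] $\gamma\le C/\e$ and $\|\one_{B(o,1)}\one_{[E-\e,E+\e]}(H)\one_{B(o,1)}\|\le C\e\gamma(o)$.
\item[(ii)] In coordinates adapted to $(o,\xi)$, for every $y'>0$,
\[
\int_{\R^n}a_{o,\xi}(o')\,\Phi_{o',\xi}(u)\,\frac{dx'}{y'^n}\le C\Phi_{o,\xi}(u).
\]
\item[(iii)] $\|u\|_{o,\xi}^2\le CM(o)\Phi_{o,\xi}(u)$ and $\|\nabla u\|_{o,\xi}^2\le C(1+M(o))\Phi_{o,\xi}(u)$.
\item[(iv)] $M\le CN$. If the law of the medium is preserved by $G$, then $\EE N(o)^p\le C\,\EE\gamma(o)^p$.
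\end{itemize}
\end{lemma}

\begin{proof}
(i) The first bound holds because $a_{o,\xi}\ge c$ on $B(o,1)$. Let $f$ be a unit vector supported in this ball and let $u=\one_{[E-\e,E+\e]}(H)f$. Then $\Phi_{o,\xi}(u)\le C\e\|u\|^2$, and so
\[
\|u\|^2=\langle f,u\rangle\le C\|u\|_{L^2(B(o,1))}\le C(\e\gamma(o))^{1/2}\|u\| .
\]

(ii) For every $z$ and $y'$ we have $\int a_{o',\xi}(z)\,y'^{-n}dx'\le C$. Integrate \eqref{eq:weights} against $y'^{-n}dx'$, and then against $e_u(z)$.

(iii) The weights vary slowly, so
\[
\|u\|_{o,\xi}^2\le C\int w_{o,\xi}(o')\|u\|^2_{L^2(B(o',1))}\,do'
\le CM(o)\int e^{-d(o,o')/4}a_{o,\xi}(o')\Phi_{o',\xi}(u)\,do'.
\]
Now apply \eqref{eq:geom} and (ii). The gradient bound follows from Caccioppoli's inequality on unit balls, since $|(H-E)u|^2\le e_u$ and $w_{o,\xi}\le a_{o,\xi}$.

(iv) The function $\log M$ is Lipschitz, which gives $M\le CN$. From
\[
\|u\|^2_{L^2(B(o,1))}\le C\int_{B(o,2)}\|u\|^2_{L^2(B(o',1))}\,do'
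\]
we get $\gamma(o)\le C\int_{B(o,2)}\gamma$. Hence $M(o)^p\le C\int e^{-pd(o,\cdot)/4}\gamma^p$, and $\EE M^p\le C\,\EE\gamma^p$ because $p>4n$. In polar coordinates at $o$,
\[
N(o)^2\le C\int_{S^n}\sup_{T\ge1}\frac1T\int_0^TM(\exp_o r\nu)^2\,dr\,d\nu .
\]
For each $\nu$ the process $r\mapsto M(\exp_o r\nu)^2$ is stationary. By Wiener's dominated ergodic theorem \cite{Wi}, the supremum of the time averages of a stationary process $(X_r)$ has $L^q$ norm at most $C_q\|X_0\|_q$ when $q>1$. We use this with $q=p/2$.
\end{proof}

\subsection{Free waves and tangent waves}
Fix $(o,\xi)$ and adapted coordinates. Let $\mathcal S$ be the set of pairs $(k,U)$ such that $k>0$, $E=n^2/4+k^2\in I$, $-\Delta U=EU$ on $\HH$ and $\|U\|_{o,\xi}<\infty$. We give it the topology of locally smooth convergence, and we usually omit $k$. By elliptic estimates and Fatou's lemma, the subsets $\{\|U\|_{o,\xi}\le\Lambda\}$ are compact. The function $v(t,x)=y^{-n/2}U(x,y)$ satisfies
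\begin{equation}\label{eq:v}
\partial_t^2v+k^2v=-e^{-2t}\Delta_xv .
\end{equation}
The solutions $U=y^{n/2}(\alpha e^{ikt}+\beta e^{-ikt})$ with $\alpha,\beta\in\C$ belong to $\mathcal S$. We call them \emph{plane waves from $\xi$}. A plane wave is \emph{normalized at $o$} if $|\alpha|+|\beta|=1$, and in that case $\|U\|_{L^2(B(o,1))}\ge c_0>0$.

We need the following facts on boundary values. They are of a classical kind, and a direct proof is given in Appendix~\ref{s:app}.

\begin{lemma}\label{l:bv}
For each $U\in\mathcal S$ there are tempered distributions $\alpha,\beta$ on $\R^n$ such that, for every Schwartz function $\psi$,
\begin{equation}\label{eq:bv}
\int v(t,x)\psi(x)\,dx=\alpha(\psi)e^{ikt}+\beta(\psi)e^{-ikt}+O(e^{-t})\qquad\text{as }t\to+\infty .
\end{equation}
For $\psi\in C_c^\infty$, the numbers $\alpha(\psi),\beta(\psi)$ are continuous on each set $\{\|U\|_{o,\xi}\le\Lambda\}$. If $\alpha,\beta$ are constant functions, then $U$ is the plane wave with these amplitudes. In particular $U=0$ if $\alpha=\beta=0$.
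\end{lemma}

\begin{lemma}\label{l:tangent}
Consider media of strengths $\lambda_i\to0$, parameters $E_i\to E$ and $\e_i\in(0,1]$, and points $\xi_i\to\xi$. Let $u_i\in D(H_i)$ satisfy $\Phi_{o,\xi_i}(u_i)\to0$ and $\sup_iM_i(o)\Phi_{o,\xi_i}(u_i)<\infty$. Then a subsequence converges, strongly in $L^2_{\rm loc}$ and weakly in $H^1_{\rm loc}$, to some $U\in\mathcal S$ of energy $E$, and $\|U\|_{o,\xi}\le\liminf\|u_i\|_{o,\xi_i}$.
\end{lemma}

\begin{proof}
Lemma~\ref{l:basic}(iii) bounds $u_i$ in $H^1_{\rm loc}$. The coefficients converge uniformly to those of $-\Delta$, and $(H_i-E_i)u_i\to0$ in $L^2_{\rm loc}$. We conclude by Rellich's theorem and Fatou's lemma.
\end{proof}

We call such a limit a \emph{tangent wave}.

\section{Intermediate lemmata}\label{s:lemmata}

Everything in this section is deterministic. Let $\Lambda,h\ge1$ and $\eta,\theta\in(0,1)$.

\begin{definition}\label{d:trapped}
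A direction $\xi\in\partial\HH$ is \emph{trapped at $o$} if $M(o)<\Lambda h$ and there are $u\in D(H)$ and a plane wave $U$ from $\xi$, of energy $E$ and normalized at $o$, such that
\[
\Phi_{o,\xi}(u)<\Lambda/h,\qquad\|u-U\|_{L^2(B(o,1/\eta))}<\eta .
\]
We set $F(o,o')=1$ if some direction $\xi$ trapped at $o'$ satisfies $\angle_{o'}(\xi,o)<\theta$, and $F(o,o')=0$ otherwise.
\end{definition}

The proof of Theorem~\ref{thm:main} rests on two facts:
\begin{itemize}
\item[(i)] the directions trapped at one point are close to each other;
\item[(ii)] if $\gamma(o)$ is large and comparable to $N(o)$, then $F(o,\cdot)=1$ on a fixed proportion of a large ball.
\end{itemize}
They are Lemma~\ref{l:one} and Lemma~\ref{l:many}.

\begin{lemma}\label{l:one}
For all $\Lambda,\theta$ there is $\eta\in(0,c_0/2)$ such that, if $\lambda\le\eta$ and $h\ge1/\eta$, any two directions trapped at a point $o$ form an angle at most $\theta$ at $o$.
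\end{lemma}

\begin{proof}
Suppose not, and take counterexamples with $\eta_i\to0$. After applying isometries, $o$ is fixed. Along a subsequence the two directions $\xi_i,\xi_i'$ converge to $\xi\ne\xi'$. By Lemma~\ref{l:tangent} and Definition~\ref{d:trapped}, the corresponding functions $u_i,u_i'$ converge to nonzero plane waves $U,U'$ from $\xi,\xi'$, with the same $k$. In half-space coordinates in which $\xi=\infty$ and $\xi'=0$,
\[
U=y^{n/2}(\alpha y^{-ik}+\beta y^{ik}),\qquad U'=P^{n/2}(\alpha'P^{-ik}+\beta'P^{ik}),\qquad P=\frac{y}{|x|^2+y^2},
\]
where $(\alpha,\beta)\ne0$ and $(\alpha',\beta')\ne0$.

Let $\chi=\varphi(x)\chi_0(y)$, where $\varphi\in C_c^\infty(\R^n\setminus\{0\})$ and $\chi_0$ is smooth, equals $1$ near $0$ and vanishes for $y\ge1$. The closure of $\spt\chi$ in $\HH\cup\partial\HH$ avoids $\xi$ and $\xi'$. So for large $i$ both $a_{o,\xi_i}$ and $a_{o,\xi_i'}$ are bounded below on $\spt\chi$, and the right side of \eqref{eq:green} tends to zero. Moreover,
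\[
|\nabla\chi|\le Ce^{-d(o,\cdot)}\one_{\spt\chi}\le Ce^{-d(o,\cdot)/2}\sqrt{w_{o,\xi_i}w_{o,\xi_i'}} .
\]
By Lemma~\ref{l:basic}(iii), the part of the left side of \eqref{eq:green} outside $B(o,r)$ is $O(e^{-r/2})$, uniformly in $i$. Inside this ball each term is the product of a strongly and a weakly convergent factor. Hence
\[
\int\nabla\chi\cdot(\overline{U'}\,\nabla U-U\nabla\overline{U'})=0 .
\]
The vector field in parentheses has zero divergence. Integrating by parts above a horosphere $\{y=\text{const}\}$ and letting $y\to0$, we get
\begin{align*}
0&=\lim_{y\to0}\int\varphi\,\big(\overline{U'}\,y\partial_yU-U\,y\partial_y\overline{U'}\big)\,\frac{dx}{y^n}\\
&=-2ik\int\varphi\,|x|^{-n}\big(\alpha\overline{\alpha'}\,|x|^{-2ik}-\beta\overline{\beta'}\,|x|^{2ik}\big)\,dx .
\end{align*}
Since $k>0$ and $\varphi$ is arbitrary, $\alpha\overline{\alpha'}=\beta\overline{\beta'}=0$. The same argument for the pair $(u_i,u_i)$ gives $|\alpha|=|\beta|$, and by symmetry $|\alpha'|=|\beta'|$. So one of the two waves vanishes, a contradiction.
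\end{proof}

In the next lemma it is essential that $\Lambda$ and $c$ do not depend on $\eta$ and $\theta$.

\begin{lemma}\label{l:many}
For every $L\ge1$ there are $\Lambda\ge1$ and $c>0$ with the following property. For all $\eta,\theta\in(0,1)$ there are $T\ge1$ and $\tau>0$ such that, whenever
\[
\lambda\le\tau,\qquad h\ge1/\tau,\qquad\gamma(o)>h,\qquad N(o)\le Lh,
\]
we have
\begin{equation}\label{eq:many}
\frac1T\int_{B(o,2T)}e^{-nd(o,o')}F(o,o')\,do'\ge c .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Estimates for a concentrated quasimode.} Assume that $\gamma(o)>h$ and $N(o)\le Lh$. Choose $\xi$ and $u$ with
\begin{equation}\label{eq:extremal}
\|u\|_{L^2(B(o,1))}=1,\qquad\Phi_{o,\xi}(u)<1/h .
\end{equation}
Lemma~\ref{l:basic} gives $\|u\|_{o,\xi}^2\le C_0L$. We work in coordinates adapted to $(o,\xi)$, and write $o'=(x',y')$ and $t'=-\log y'$. Let $Q(r,T)=\{|x|<r,\ 0<t<T\}$, and let $\avg$ denote the mean over $o'\in Q(r,T)$ with respect to $dx'dt'$. By \eqref{eq:geom}, this box lies in $B(o,T+C_r)$, and on it the measures $e^{-nd(o,\cdot)}d\mathrm{vol}$ and $dx\,dt$ are comparable, with constants depending on $r$. Lemma~\ref{l:basic}(ii) and the definition of $N$ therefore give, for all $T\ge1$,
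\begin{equation}\label{eq:averages}
\avg\big(y'^{-n}\Phi_{o',\xi}(u)\big)\le C_r/h,\qquad\avg M(o')^2\le C_rL^2h^2 .
\end{equation}
Since $\|u\|^2_{L^2(B(o',1))}\le M(o')\Phi_{o',\xi}(u)$, H\"older's inequality yields a bound in which $h$ cancels:
\begin{equation}\label{eq:holder}
\avg\Big[\big(y'^{-n}\|u\|^2_{L^2(B(o',1))}\big)^{2/3}\Big]\le C_rL^{2/3}.
\end{equation}

\smallskip
\noindent\emph{Step 2: Tangent waves and the choice of $\Lambda$.} The set
\[
\mathcal K=\{U\in\mathcal S:\ \|U\|_{L^2(B(o,1))}=1,\ \|U\|^2_{o,\xi}\le C_0L\}
\]
is compact, and its elements have nonzero boundary values. By Lemma~\ref{l:bv} there are $R\ge1$, $c_1>0$ and finitely many $\chi_l\in C_c^\infty(\{|x|<R\})$ with $|\chi_l|\le1$, such that each $U\in\mathcal K$ satisfies
\begin{equation}\label{eq:nonzero}
|\alpha(\chi_l)|+|\beta(\chi_l)|\ge c_1\qquad\text{for some }l .
\end{equation}

Let $U$ be a tangent wave of functions as in Step 1, with $\lambda\to0$ and $h\to\infty$. Then $U\in\mathcal K$, and $U$ satisfies \eqref{eq:holder} for all $T\ge1$. Take $r=R+2$. H\"older's inequality on unit balls and Fubini's theorem give
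\[
\limsup_{T\to\infty}\frac1T\int_1^T\!\!\int_{|x|<R+1}|v|^{4/3}\,dx\,dt\le C(L).
\]
By \eqref{eq:bv}, $\alpha$ and $\beta$ are the distributional limits of $T^{-1}\int_1^Te^{\mp ikt}v(t,\cdot)\,dt$. Thus on $\{|x|<R+1\}$ they are functions, with
\begin{equation}\label{eq:Lq}
\|\alpha\|_{L^{4/3}(|x|<R+1)}+\|\beta\|_{L^{4/3}(|x|<R+1)}\le C_1=C_1(L).
\end{equation}
Let $\mathcal K'$ be the set of all $U\in\mathcal K$ that satisfy \eqref{eq:Lq}.

For $\psi\in C_c^\infty(\R^n)$ set
\[
\alpha[\psi](o')=\int\alpha(x'+y'x)\psi(x)\,dx,
\]
and define $\beta[\psi]$ in the same way. For $|x'|<R$ and $t'$ large in terms of $\psi$, this involves only the values on $\{|x|<R+1\}$. Fix $\phi\in C_c^\infty(\{|x|<1\})$ with $\int\phi=1$, and let $b=|\alpha[\phi]|+|\beta[\phi]|$. For $U\in\mathcal K'$ we have $\int\alpha[\phi]\chi_l\,dx'=\alpha(\chi_l)+O(y')$, and likewise for $\beta$. So by \eqref{eq:nonzero} and \eqref{eq:Lq} there is $t_0=t_0(L)$ such that
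\[
\int_{|x'|<R}b\,dx'\ge\frac{c_1}2,\qquad\int_{|x'|<R}b^{4/3}\,dx'\le C(L)\qquad\text{for }t'\ge t_0 .
\]
Consequently there is $c_2=c_2(L)\in(0,1)$ such that, for each $t'\ge t_0$, we have $b\ge c_2$ on a proportion at least $c_2$ of $\{|x'|<R\}$.

By \eqref{eq:averages} we can choose $\Lambda_1=\Lambda_1(L)\ge1$ so that, for all $T\ge1$, the inequalities
\begin{equation}\label{eq:tame}
y'^{-n}\Phi_{o',\xi}(u)\le\Lambda_1/h,\qquad M(o')\le\Lambda_1h
\end{equation}
hold outside a proportion $c_2/8$ of $Q(R,T)$. By Lemma~\ref{l:basic}(iii) they imply $\|y'^{-n/2}u\|_{o',\xi}\le\Lambda_2$, with $\Lambda_2=\Lambda_2(L)$. We set $\Lambda=2\Lambda_1/c_2^2$.

\smallskip
\noindent\emph{Step 3: The second blow-up and the choice of $T$.} Let $\eta,\theta$ be given. There are $\sigma>0$ and finitely many $\psi_j\in C_c^\infty(\R^n)$ with $\int\psi_j=0$ that have the following property. If $U\in\mathcal S$ satisfies
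\[
\|U\|_{o,\xi}\le\Lambda_2,\qquad|\alpha(\psi_j)|+|\beta(\psi_j)|\le\sigma\quad\text{for all }j,
\]
then its distance in $L^2(B(o,1/\eta))$ from the plane wave with amplitudes $\alpha(\phi),\beta(\phi)$ is less than $c_2\eta/2$. Indeed, the waves of norm at most $\Lambda_2$ that violate this conclusion form a compact set. By Lemma~\ref{l:bv}, each of them has a nonconstant boundary value, which some test function of mean zero detects. A finite subcover provides the $\psi_j$ and $\sigma$.

Increase $t_0$ so that $\arcsin e^{-t_0}<\theta$ and $e^{-t_0}\spt\psi_j\subset\{|x|<1\}$ for all $j$. We claim that, uniformly in $U\in\mathcal K'$,
\begin{equation}\label{eq:osc}
\lim_{T\to\infty}\frac1T\int_{t_0}^T\!\!\int_{|x'|<R}\big(|\alpha[\psi_j]|+|\beta[\psi_j]|\big)\,dx'dt'=0 .
\end{equation}
To see this, write $\alpha\one_{\{|x|<R+1\}}=\alpha_1+\alpha_2$, where $\alpha_1$ is the part on which $|\alpha|\le D$. By \eqref{eq:Lq}, $\|\alpha_1\|_2^2\le CD^{2/3}$ and $\|\alpha_2\|_1\le CD^{-1/3}$. As $\widehat\psi_j(0)=0$, Plancherel's theorem gives
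\[
\int_\R\int_{\R^n}|\alpha_1[\psi_j]|^2\,dx'dt'\le C\|\alpha_1\|_2^2\,\sup_{\zeta\in\R^n}\int_0^\infty|\widehat\psi_j(y\zeta)|^2\,\frac{dy}y\le CD^{2/3}.
\]
The contribution of $\alpha$ to \eqref{eq:osc} is thus at most $C(D^{1/3}T^{-1/2}+D^{-1/3})$. The same holds for $\beta$, and $D=T^{3/4}$ proves the claim.

We can now fix $T$ so large that $Q:=Q(R,T)\subset B(o,2T)$ and, for every $U\in\mathcal K'$, the set
\[
Z=\{o'\in Q:\ t'\ge t_0,\ \ b\ge c_2,\ \ |\alpha[\psi_j]|+|\beta[\psi_j]|\le\sigma\text{ for all }j\}
\]
fills a proportion at least $c_2/2$ of $Q$.

\smallskip
\noindent\emph{Step 4: Conclusion.} We show that, for $\tau$ small enough, $F(o,\cdot)=1$ on a proportion at least $c_2/4$ of $Q$. This gives \eqref{eq:many} with $c$ depending only on $c_2$ and $R$, and hence only on $L$.

Suppose that this fails along a sequence $\tau_i\to0$, and choose $u_i$ as in \eqref{eq:extremal}. After applying isometries, $(o,\xi)$ is fixed. Along a subsequence $u_i$ converges to a tangent wave $U\in\mathcal K'$. Let $X_i\subset Q$ be the set where \eqref{eq:tame} holds for $u_i$, and let
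\[
Y=\{o'\in Q:\ \|y'^{-n/2}U\|_{o',\xi}\le\Lambda_2\}.
\]
By Fatou's lemma, a point that lies in infinitely many $X_i$ lies in $Y$. So the measure of $X_i\setminus Y$ tends to zero, and for large $i$ the set $X_i\cap Y\cap Z$ fills a proportion at least $c_2/4$ of $Q$.

Let $o'$ be in this set. In coordinates adapted to $(o',\xi)$, the wave $y'^{-n/2}U$ has the boundary values $e^{ikt'}\alpha(x'+y'\,\cdot)$ and $e^{-ikt'}\beta(x'+y'\,\cdot)$. By Step 3, $y'^{-n/2}U/b(o')$ is within $\eta/2$, in $L^2(B(o',1/\eta))$, of a plane wave normalized at $o'$. The box $Q$ is bounded, $u_i\to U$ in $L^2_{\rm loc}$, and $k_i\to k$. Hence for $i$ large, independently of $o'$, the function $y'^{-n/2}u_i/b(o')$ is within $\eta$ of a normalized plane wave of energy $E_i$. Together with \eqref{eq:tame} and the choice of $\Lambda$, this shows that $\xi$ is trapped at $o'$.

Finally, the geodesic from $o'$ to $o$ is vertical or rises along a half-circle of radius at least $1$. So $\angle_{o'}(\xi,o)\le\arcsin y'<\theta$. Thus $F(o,o')=1$ on $X_i\cap Y\cap Z$, a contradiction.
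\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If the law is preserved by a lattice $\Gamma$, we average its translates over $G/\Gamma$. The new law is preserved by $G$, and translating a medium replaces $H$ by a unitarily equivalent operator. So we may assume that the law is preserved by $G$. We also enlarge $I$ slightly, so that it suffices to prove absolute continuity in its interior.

\smallskip
\noindent\emph{Step 1: The moment bound.} By Lemma~\ref{l:basic}(iv) we can fix $L$ with $L^{-p}\EE N^p\le\frac14\EE\gamma^p$. Let $\Lambda,c$ be given by Lemma~\ref{l:many}. For a number $\theta$ to be chosen below, take $\eta$ from Lemma~\ref{l:one}, and then $T,\tau$ from Lemma~\ref{l:many}. Put $\lambda_0=\min(\eta,\tau,\frac12)$, and let $\lambda\le\lambda_0$ and $h\ge1/\lambda_0$.

If some direction is trapped at $o'$, then $\gamma(o')>c'h$ with $c'=c_0^2/(4\Lambda)$, because $\eta<c_0/2$. By Lemma~\ref{l:one}, the points $o$ with $F(o,o')=1$ lie in a cone with vertex $o'$ and half-angle $2\theta$. Hence
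\begin{equation}\label{eq:few}
\frac1T\int_{B(o',2T)}e^{-nd(o,o')}F(o,o')\,do\le C\theta^n\,\one_{\{\gamma(o')>c'h\}},
\end{equation}
where $C$ depends only on $n$.

The group $G$ is transitive on ordered pairs of points at a given distance, so $\EE F(o,o')$ depends only on $d(o,o')$. The left sides of \eqref{eq:many} and \eqref{eq:few} therefore have the same expectation. It follows that
\[
\PP(\gamma>h)\le\PP(N>Lh)+\frac{C\theta^n}{c}\,\PP(\gamma>c'h)\qquad\text{for all }h\ge1/\lambda_0 .
\]
Multiplying by $ph^{p-1}$ and integrating, we obtain
\[
\EE\gamma^p\le\lambda_0^{-p}+\Big(\frac14+\frac{C\theta^n}{c\,c'^p}\Big)\EE\gamma^p .
\]
Neither $c$ nor $c'$ depends on $\theta$, so we can choose $\theta$ to make the bracket at most $\frac12$. Since $\gamma\le C/\e$, the last term is finite and can be absorbed. Thus $\EE\gamma^p\le2\lambda_0^{-p}$ for all $E\in I$ and $\e\in(0,1]$. By Lemma~\ref{l:basic}(i), this proves (ii).

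\smallskip
\noindent\emph{Step 2: The spectral type.} Fix a unit ball $B$. By (ii), Fubini's theorem and Fatou's lemma, almost surely
\[
\liminf_{j\to\infty}\int_I\big(j\,\|\one_B\one_{[E-1/j,E+1/j]}(H)\one_B\|\big)^p\,dE<\infty .
\]
Let $\mu_f$ be the spectral measure of a function $f$ supported in $B$. The functions $E\mapsto\frac j2\mu_f([E-\frac1j,E+\frac1j])$ converge to $\mu_f$ as distributions, and a subsequence of them is bounded in $L^p(I)$. So $\mu_f$ has an $L^p$ density in the interior of $I$. Countably many unit balls cover $\HH$, and hence $H$ has no singular spectrum there.

For the last claim in (i), consider $\mathcal L=-\operatorname{div}A\nabla+\rho(V+1)$ as a map $H^1\to H^{-1}$. It is uniformly coercive and differs from $-\Delta+1$ by $O(\lambda)$. The resolvent $(H+1)^{-1}$ is unitarily equivalent to $\rho^{1/2}\mathcal L^{-1}\rho^{1/2}$ on $L^2(\HH)$, which is within $C\lambda$ of $(-\Delta+1)^{-1}$ in norm. Since $I$ lies in the spectrum of $-\Delta$, the claim follows, after decreasing $\lambda_0$ if necessary.
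\end{proof}

\section{Proof of Theorem \ref{thm:strip}}\label{s:strip}

We may assume that $S$ is diagonal. Channel $j$ is \emph{open} if $E-s_j=2\sqrt K\cos k_j$ with $k_j\in(0,\pi)$, and \emph{closed} otherwise. This division does not depend on $E\in I$, and the assumption on $I$ gives
\begin{equation}\label{eq:nonres}
k_j+k_l\ne\pi\qquad\text{for all open }j,l .
\end{equation}
Put $n=\log K$, so that spheres of radius $r$ have $\asymp e^{nr}$ points. In a closed channel the kernel of $(\mathcal A+s_j-E)^{-1}$ is a multiple of $\zeta^{d(\cdot,\cdot)}$ with $|\zeta|<K^{-1/2}$. Fix $\delta>0$ such that $|\zeta|\le e^{-n/2-3\delta}$ for all closed channels and all $E\in I$, and fix $p>\max(2,n/\delta)$.

An end $\xi$ gives each vertex a parent, its neighbour towards $\xi$, and $K$ children. Let $t(z)$ be the generation of $z$, with $t(o)=0$, and let $o\wedge z$ be the last common ancestor of $o$ and $z$. We now set
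\[
a_{o,\xi}(z)=e^{-(n+\delta)d(o,o\wedge z)},\qquad w_{o,\xi}=a_{o,\xi}\,e^{-2\delta d(o,\cdot)},\qquad M(o)=\sup_{o'}e^{-\delta d(o,o')}\gamma(o').
\]
The definitions of $\Phi,\gamma,N$ and of trapped directions are unchanged, with sums in place of integrals, closed balls, and $\lambda$ a bound for $\|W\|$. A plane wave from $\xi$ vanishes in the closed channels, and in the open ones it equals
\[
U_j(z)=K^{-t/2}(\alpha_je^{ik_jt}+\beta_je^{-ik_jt}),\qquad t=t(z).
\]
The angle $\theta$ is replaced by an integer $J$. We put $F(o,o')=1$ if the path from $o'$ to $o$ shares its first $J$ edges with the ray from $o'$ to a direction trapped at $o'$.

\begin{proof}[Proof of Theorem \ref{thm:strip}]
\emph{Step 1: Preliminary estimates.} One of the vertices $o\wedge o'$ and $o'\wedge z$ is equal to $o\wedge z$ or is an ancestor of it. This gives \eqref{eq:weights} with $C=1$. The sum of $a_{o',\xi}(z)$ over the vertices $o'$ of one generation is at most $\sum_{l\ge0}e^{-\delta l}$. With these two facts the proof of Lemma~\ref{l:basic} applies, the gradient bound being unnecessary. Lemma~\ref{l:tangent} holds with pointwise convergence.

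\smallskip
\noindent\emph{Step 2: Free waves.} Let $U$ solve the equation with $W=0$, and let $\|U\|_{o,\xi}<\infty$. Let $g$ be the Green function of a closed channel $j$, with pole at $z_0$. Grouping the vertices $z$ according to $l=d(o,o\wedge z)$ and $r=d(o\wedge z,z)$, we find
\[
\sum_z\frac{|g(z)|^2}{w_{o,\xi}(z)}\le C\sum_{l,r\ge0}e^{nr}e^{-(n+6\delta)(l+r)}e^{(n+\delta)l+2\delta(l+r)}<\infty .
\]
So we may sum by parts, and $U_j(z_0)=\sum g\,(\mathcal A+s_j-E)U_j=0$. Thus $U$ vanishes in the closed channels.

For a vertex $z$, let $X(z)=(\alpha,\beta)$ be the amplitudes of the unique plane wave that agrees with $U$ at $z$ and at its parent. The equation at $z$ says that $X(z)$ is the mean of $X$ over the children of $z$. Hence the values $X_t$ along a uniformly random ray descending from $o$ form a martingale.

\smallskip
\noindent\emph{Step 3: The analogue of Lemma~\ref{l:one}.} We claim that, given $\Lambda$ and $J$, the following holds for $\eta$ small, $\lambda\le\eta$ and $h\ge1/\eta$: the rays from $o$ to the directions trapped at $o$ pass through at most $2m$ vertices at distance $J$.

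Otherwise we obtain, in the limit, nonzero plane waves from $2m+1$ distinct ends. Let $U,U'$ be two of them, from $\xi,\xi'$, with generation functions $t,t'$. Take a vertex $z$ on the line $(\xi,\xi')$ and a neighbour $z'$ of $z$ off this line. On the half-tree beyond $z'$ both weights $a$ are bounded below. Green's formula on this half-tree, as in \eqref{eq:green}, gives in the limit $\overline{U'(z)}\cdot U(z')-\overline{U'(z')}\cdot U(z)=0$. This means that
\[
\sum_{j\text{ open}}\sin k_j\,\big(\alpha_j\overline{\alpha_j'}\,e^{ik_j(t-t')}-\beta_j\overline{\beta_j'}\,e^{-ik_j(t-t')}\big)=0\qquad\text{at }z .
\]
As $z$ moves along the line, $t-t'$ runs through a coset of $2\mathbb Z$. By \eqref{eq:nonres}, no $e^{2ik_j}$ equals any $e^{-2ik_l}$. Also, $e^{2ik_j}=e^{2ik_l}$ only if $k_j=k_l$. Therefore
\[
\sum_{j:\,k_j=\kappa}\alpha_j\overline{\alpha_j'}=\sum_{j:\,k_j=\kappa}\beta_j\overline{\beta_j'}=0\qquad\text{for every }\kappa .
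\]
So the amplitude vectors are $2m+1$ nonzero, pairwise orthogonal vectors in a space of dimension at most $2m$. This contradiction proves the claim. It gives \eqref{eq:few} with $mK^{-J}$ in place of $\theta^n$.

\smallskip
\noindent\emph{Step 4: The analogue of Lemma~\ref{l:many}.} Replace $Q(r,T)$ by the descendants of $o$ in generations $1,\dots,T$, each with weight $K^{-t}/T$, and replace $y'^{-n}$ by $K^{t(o')}$. Then \eqref{eq:averages} and \eqref{eq:holder} follow as before.

Let $U$ be a tangent wave of functions satisfying \eqref{eq:extremal}. Its norm on $B(o,1)$ is $1$, so $\|X_t\|_1\ge\|X_1\|_1\ge c_1>0$ for $t\ge1$. The norms $\|X_t\|_{4/3}$ are nondecreasing, and \eqref{eq:holder} bounds the Ces\`aro means of their $4/3$ powers. So they are at most $C_1(L)$. Hence $b=|\alpha|+|\beta|\ge c_2(L)$ on a proportion at least $c_2(L)$ of each generation. We choose $\Lambda_1$ and $\Lambda$ as in \eqref{eq:tame}.

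The martingale has a limit in $L^{4/3}$. Split this limit at height $D$ as in the proof of \eqref{eq:osc}, and use the orthogonality of the increments for the bounded part. This gives
\[
\frac1T\sum_{t\le T}\|X_{t+1}-X_t\|_1\le C(L)\,T^{-1/4}.
\]
Given $\eta$ and $J$, take $T$ large. Outside an arbitrarily small proportion of the vertices $o'$, we then have $t(o')>J+1/\eta+1$, and the oscillation of $X$ on $B(o',1/\eta)$ is as small as we wish. So for a proportion at least $c_2/2$ of the vertices, $b(o')\ge c_2$ and $K^{t(o')/2}U/b(o')$ is within $\eta/2$ of a normalized plane wave on this ball.

Only finitely many vertices are involved. For large $i$, the direction $\xi$ is therefore trapped at each of these vertices at which $u_i$ satisfies \eqref{eq:tame}. There $F(o,o')=1$, because $o$ lies on the ray from $o'$ to $\xi$. Arguing by contradiction as in Lemma~\ref{l:many}, we obtain \eqref{eq:many} with $c=c(L)$.

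\smallskip
\noindent\emph{Step 5: Conclusion.} The group $\operatorname{Aut}(\TT)$ is transitive on ordered pairs of vertices at a given distance. We now have Lemma~\ref{l:basic}, \eqref{eq:many} and \eqref{eq:few}. The moment bound and the absolute continuity follow from them as in Section~\ref{s:proof}, with $J$ large in place of $\theta$ small.
\end{proof}

\appendix
\section{Proof of Lemma \ref{l:bv}}\label{s:app}

\begin{proof}[Proof of Lemma \ref{l:bv}]
For a Schwartz function $\psi$ let $f_\psi(t)=\int v(t,x)\psi(x)\,dx$ and $[\psi]=\|(1+|x|)^{n+2}\psi\|_2$. For $t\ge0$ we have $w_{o,\xi}\ge ce^{-t/2}(1+|x|)^{-n-2}$. Together with \eqref{eq:v}, this gives
\[
\int_0^\infty e^{-t/2}|f_\psi|^2\,dt\le C\|U\|_{o,\xi}^2[\psi]^2,\qquad f_\psi''+k^2f_\psi=-e^{-2t}f_{\Delta\psi}.
\]
The equation holds first for $\psi\in C_c^\infty$, and then for all $\psi$ by density. Write $f_\psi=c_+e^{ikt}+c_-e^{-ikt}$, where
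\[
c_\pm=\pm\frac{e^{\mp ikt}}{2ik}\,(f_\psi'\pm ikf_\psi),\qquad\text{so that}\qquad|c_\pm'|=\frac{e^{-2t}}{2k}\,|f_{\Delta\psi}| .
\]
Thus $c_+$ and $c_-$ have limits $\alpha(\psi)$ and $\beta(\psi)$, with error at most $Ce^{-t}\|U\|_{o,\xi}[\Delta\psi]$. Using also the $L^2$ bounds for $f_\psi$ and $f_\psi''$ on $[0,1]$, we get
\begin{equation}\label{eq:supf}
\sup_{t\ge0}\big(|c_+|+|c_-|\big)\le C\|U\|_{o,\xi}\big([\psi]+[\Delta\psi]\big).
\end{equation}
This proves \eqref{eq:bv} and shows that $\alpha,\beta$ are tempered. For $\psi\in C_c^\infty$, the numbers $c_\pm(t)$ depend continuously on $(k,U)$, and they converge uniformly on bounded sets as $t\to\infty$. This gives the continuity statement.

For the last statement we subtract a plane wave and assume that $\alpha=\beta=0$. Then
\[
|f_\psi(t)|\le\frac1k\int_t^\infty e^{-2s}|f_{\Delta\psi}(s)|\,ds .
\]
Iterating $j$ times, we find for $t\ge0$ that
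\[
|f_\psi(t)|\le\frac1{(2k)^j\,j!}\,\sup_{s\ge0}|f_{\Delta^j\psi}(s)| .
\]
If $\widehat\psi\in C_c^\infty$, then $[\Delta^j\psi]\le C_\psi^{\,j+1}$. By \eqref{eq:supf} the right side then tends to zero as $j\to\infty$. Such $\psi$ are dense in the Schwartz space, so $v=0$ for $t>0$. Since $U$ is real analytic, $U=0$.
\end{proof}

\end{document}
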